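\documentclass[twoside,12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\eps{\varepsilon}
\def\ph{\varphi}
\def\dt{\partial_t}

\begin{document}
\title{Unbounded densities in finite time for the Shigesada--Kawasaki--Teramoto population model in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the densities in the multi-species Shigesada--Kawasaki--Teramoto model need not remain bounded. For every sufficiently large number of species we find strictly positive self- and cross-diffusion coefficients with the following property. On every smooth bounded domain of $\R^3$, and for all linear diffusion rates and Lotka--Volterra reactions, some smooth positive solution of the no-flux problem becomes unbounded in finite time. If one species is allowed to exert no pressure, its singularity can be of order $|x|^{-\beta}$ for any $\beta<2$, so that blow-up occurs in $L^p$ for any prescribed $p>3/2$. The proof constructs radial self-similar profiles and then transplants them to bounded domains.
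\vskip3mm
\noindent{\bf Key words:} Cross-diffusion, population dynamics, boundedness of solutions, blow-up, self-similar solutions.
\vskip3mm
\noindent{\bf AMS Subject Classification:} 35B44, 35C06, 35K51, 35K59, 92D25.
\end{abstract}

\section{Introduction}
Cross-diffusion systems describe populations whose members move faster where it is crowded. The standard example is the model of Shigesada, Kawasaki and Teramoto \cite{SKT}. For $N$ species in a bounded domain $\Omega$ it reads
\begin{equation}\label{P}
\begin{aligned}
\dt u_i&=\Delta\big(a_{i0}u_i+u_ip_i(u)\big)+u_i\Big(b_{i0}-\sum_{j=1}^Nb_{ij}u_j\Big)&&\text{in }\Omega,\\
\partial_{\bf n}u_i&=0&&\text{on }\partial\Omega,
\end{aligned}
\end{equation}
where $p_i(u)=\sum_{j=1}^Na_{ij}u_j$. Here $u_i$ is the density of the $i$th species, $a_{i0}\ge0$ is its linear diffusion rate, and the $a_{ij}\ge0$ measure self-diffusion ($i=j$) and cross-diffusion ($i\neq j$).

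Local classical solutions are provided by Amann's theory \cite{Am}. Global weak solutions were obtained by entropy methods for two species in \cite{CJ}, and for more species under detailed balance or weak cross-diffusion in \cite{CDJ}; see also \cite{DH}. These methods do not show that the densities are bounded. The question matters for regularity, since the partial regularity theory of \cite{BRZ} assumes boundedness, and for triangular systems boundedness is a continuation criterion \cite{Be}.

All pressures in \eqref{P} are repulsive, and the answers known to us are affirmative. They cover triangular two-species systems \cite{HNP,BDD}, planar systems with additional structure \cite{Le}, and perturbative regimes \cite{DM}. The strongest is the recent preprint \cite{two}, which establishes global classical solvability and uniform density bounds for two species in every dimension, under the coefficient assumptions stated there. Singularities are known for other parabolic systems \cite{SJ,Mo,PS}, but those examples use coefficients or reactions designed for the purpose. We know of no unbounded solution of \eqref{P} arising from smooth data.

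In this work we prove that, with many species, boundedness fails in dimension three. Our main results are the following (see Theorem \ref{thm:main}).
\begin{itemize}
\item[(i)] For all large $N$ there are coefficients $a_{ij}>0$ for which all the densities of a smooth solution tend to infinity at a prescribed point in finite time. The domain, the $a_{i0}\ge0$ and the reaction coefficients are arbitrary.
\item[(ii)] For every $p>3/2$ there are coefficients $a_{ij}\ge0$ for which the $L^p$-norm blows up. The range of singularities $|x|^{-\beta}$, $\beta<2$, behind this statement is optimal among self-similar profiles of the kind considered here.
\end{itemize}
We do not estimate the number of species. Our matrices do not satisfy detailed balance, and we make no claim about that case.

The mechanism is radial and self-similar. A species with large diffusivity and a mass excess near the origin has a potential $u_ip_i$ with a tail of order $1/r$. A network of such species turns these tails into a steep increasing function of $r$. A small auxiliary group contains a clock, whose density grows exponentially in $r$. The clock lowers the diffusivities of the network species one at a time, which gives them their mass excesses. The steep output of the network then stops the clock. Programming a blow-up with auxiliary components is an idea found, in another setting, in Tao's work \cite{Ta}. Our matching argument is of Poincar\'e--Miranda type, and the passage to bounded domains uses a discrete form of Kondrat'ev's method \cite{Ko}.

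The paper is organised as follows. Section \ref{sec:set} fixes the notation and treats a scalar equation. In Section \ref{sec:prof} we state and prove the existence of profiles. In Section \ref{sec:app} we apply it to \eqref{P}.

\section{Mathematical setting and preliminary results}\label{sec:set}
We write $F_i(u)=u_ip_i(u)$. For positive $u$ and $p_i(u)$,
\begin{equation}\label{jac}
F'(u)={\rm diag}(F_i)\,(I+\Pi)\,{\rm diag}(u_i)^{-1},\qquad \Pi_{ij}=a_{ij}u_j/p_i,
\end{equation}
and $\Pi$ is a stochastic matrix. If all $a_{ij}>0$, Gershgorin's theorem applied to ${\rm diag}(p_i)(I+\Pi)$ places the spectrum of $F'(u)+{\rm diag}(a_{i0})$ in $\{{\rm Re}>0\}$. By block triangularity, this remains true if we append a species with a zero column and a nonzero row. In both cases smooth positive data determine a unique maximal classical solution \cite{Am}.

We use the following linear theory \cite{So,DHP}. Let $A$ be a smooth matrix field on a smooth closed bounded cylinder, with spectrum in $\{{\rm Re}>0\}$, and let $5<q<\infty$. Then $\dt h-\Delta(Ah)=f$, with zero initial and Neumann data, has a unique solution, and $\|h\|_{W^{2,1}_q}\le C\|f\|_{L^q}$. The maps $h\mapsto h,\nabla h$ are compact from $W^{2,1}_q$ into $C^0$. The usual local $L^q$ and Schauder estimates hold as well.

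For functions of $r>0$ we put $\tau=\log r$ and $\dot f=rf'$. On a half-line $[r_*,\infty)$ we use the space $E$ with norm $\|f\|_E=\sup|f|+{\rm ess\,sup}|\dot f|$. The notation $f\asymp g$ means $C^{-1}g\le f\le Cg$.

Given $p(r)>0$ and $\gamma\ge0$, consider radial solutions in $\R^3$ of
\begin{equation}\label{scalar}
\Delta(pU)=rU'+\gamma U .
\end{equation}
With $v=pU$, $k=3-\gamma$ and $M=r^3U-r^2v'$, this is the system
\begin{equation}\label{vM}
v'=rv/p-M/r^2,\qquad M'=kr^2v/p .
\end{equation}
A solution is {\em regular} if $v(0)>0$ and $M(0)=0$. Where $v>0$ we set
\[
y=r^2/p,\qquad w=-\dot v/v,\qquad z=y+w=M/(rv).
\]
Direct computation gives
\begin{gather}
\dot z=y(k-z)+z(z-1),\qquad (\log v)^{\displaystyle\cdot}=y-z,\label{z}\\
\dot w=\mathcal F(w):=w(w-1)+y\,(w+\dot p/p-\gamma),\label{w}\\
r^\gamma U=r^{-k}M\,(1-w/z),\qquad \big(\log(r^{-k}M)\big)^{\displaystyle\cdot}=-kw/z .\label{amp}
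\end{gather}
Regular solutions have $z\ge0$ if $k>0$. Note that \eqref{z} involves no derivative of $p$.

If \eqref{w} has a bounded solution on $[r_*,\infty)$, we call $\ph=r^\gamma U/U(1)$ the {\em response} to $p$.

\begin{lem}\label{lem:resp}
Let $0\le\gamma\le1/8$ and $p=r^{-\gamma}e^h$ with $\|h\|_E\le L$.
\begin{itemize}
\item[(a)] For some $R=R(L)$, \eqref{w} has a unique bounded solution on $[R,\infty)$. It satisfies
\[
|w(r)-2\gamma|\le{\rm ess\,sup}_{[r,\infty)}|\dot h|+C(L)r^{-2},\qquad \log(r^\gamma U)={\rm const}+O_L(r^{-2}).
\]
\item[(b)] Let $w_\pm$ be bounded on a half-line, with $\dot w_+\le\mathcal F(w_+)$ and $\dot w_-\ge\mathcal F(w_-)$. Then $w$ exists there and $w_-\le w\le w_+$.
\item[(c)] Let $\gamma_m\to\gamma$ and $h_m\to h$ locally uniformly, with $\|h_m\|_E\le L$, and let $p$ have a response. Then so has $p_m$ for large $m$. Moreover, $w_m\to w$ and $\ph_m\to\ph$ locally uniformly, and $\log\ph_m$ is bounded in $E$. If $h_m\to h$ in $E$ and $\dot h(\infty)=0$, then $\ph_m\to\ph$ in $E$ and $\dot\ph(\infty)=0$.
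\end{itemize}
\end{lem}
\begin{proof}
Bounded solutions are the fixed points of
\[
w(\tau)=\int_\tau^\infty y(s)\,e^{-\int_\tau^sy}\,\Big(2\gamma-\dot h-\frac{w(w-1)}y\Big)(s)\,ds .
\]
The kernel has mass one and $y\ge e^{-L}r^2$. Hence this map contracts the ball of radius $L+2$ when $r\ge R(L)$. The asymptotics of $U$ follow from \eqref{amp}.

The difference $d=w-w_+$ obeys $\dot d\ge(y+w+w_+-1)d$, so it would be unbounded if it were positive somewhere. The same applies to $w_--w$. This proves (b) and uniqueness.

In (c), any limit of $z_m$ on $[R,\infty)$ solves \eqref{z} with $w$ bounded, and so it equals $z$. Continuous dependence covers $[r_*,R]$. The remaining claims follow from (a) and $\dot\ph/\ph=2\gamma-w-\dot h$.
\end{proof}

We call a family of functions {\em flat} if $\lim_{R\to\infty}\limsup\,{\rm osc}_{[R,\infty)}=0$, the upper limit being taken along the family.

\begin{lem}\label{lem:large}
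(a) Let $\gamma=0$. Let $q$ be rational and positive on $[1/2,\infty)$, with $q=q_\infty(1+b/r+O(r^{-2}))$ and $q_\infty,b>0$. As $D\to\infty$, the response to $Dq$ on $[1/2,\infty)$ exists and converges in $E$ to a multiple of $(1+b/r)/q$. Also $z\to b/(b+r)$ locally uniformly.

(b) Fix $0<\gamma\le1/8$. Let $p=Dr^{-\gamma}q_D$ on $[1,\infty)$, where $\|\log q_D\|_E\le L$ and $q_D$ is flat as $D\to\infty$. Then the response exists for large $D$, and $z\to1$ locally uniformly. Moreover, with $C=C(L)$,
\[
|w|\le C,\qquad \ph\le Cr^{-1/2}+o(1)\quad\text{uniformly on }[1,\infty).
\]
\end{lem}
\begin{proof}
(a) The functions $\omega_c=c/(c+r)$ solve $\dot\omega=\omega(\omega-1)$. For $0<c<b<c'$, Lemma \ref{lem:resp}(b) gives $\omega_c\le w\le\omega_{c'}$ on a half-line independent of $D$. On compact sets $y\to0$, so these bounds hold asymptotically down to $r=1/2$. Thus $w\to\omega_b$ locally uniformly and $|w|\le C/r$, which proves (a).

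(b) Choose $R$ with $y(R)=1$ and put $s=r/R$. Then $R\to\infty$, and $y/s^{2+\gamma}\to1$ locally uniformly in $s>0$ by flatness. For $p=s^{-\gamma}$ the barriers $2\gamma$ and $1$ show that the response exists for all $s>0$, with $2\gamma\le w\le1$. Hence $w\to1$ as $s\to0$.

Fix $0<\vartheta\le1/8$. By Lemma \ref{lem:resp}(c) there is $s_0$ such that, for large $D$, we have $|z(Rs_0)-1|\le\vartheta$ and $y\le\vartheta/10$ on $[1,Rs_0]$. On that interval the strip $|z-1|\le\vartheta$ is backward invariant for \eqref{z}. In particular $w\ge3/4$ there, so that $\ph\le e^{2L}r^{2\gamma-3/4}\le e^{2L}r^{-1/2}$. For $r\ge Rs_0$, $\ph$ is comparable to $\ph(Rs_0)=o(1)$. The bound on $w$ follows from the convergence on compact $s$-intervals and Lemma \ref{lem:resp}(a).
\end{proof}

\begin{lem}\label{lem:small}
Fix $0<\gamma<2$. Let $p=\eps q_\eps$ on an interval $[0,R_\eps]$ of bounded length, where $q_\eps\asymp1$ and $q_\eps(\sqrt\eps\,s)\to1$ locally uniformly as $\eps\to0$. Then the regular solution is positive for small $\eps$, and $z\to k$ uniformly away from $r=0$. Moreover, $\eps\log(v(r)/v(0))-\int_0^rs\,ds/q_\eps\to0$ uniformly.
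\end{lem}
\begin{proof}
In the variable $s=r/\sqrt\eps$, the function $v/v(0)$ converges to ${}_1F_1(\gamma/2;3/2;s^2/2)\sim Cs^{\gamma-3}e^{s^2/2}$. For this limit $z\to k$ as $s\to\infty$. So we can choose $s_0$ such that $|z-k|<1$ at $s_0$ and $y\ge20$ beyond $s_0$. The strip $|z-k|\le1$ is then forward invariant, and all claims follow from \eqref{z}.
\end{proof}

\section{Self-similar profiles}\label{sec:prof}
A {\em profile} with exponents $\gamma_1,\dots,\gamma_N$ is a smooth positive radial map $U:\R^3\to\R^N$ such that
\begin{equation}\label{prof}
\Delta\big(U_ip_i(U)\big)=rU_i'+\gamma_iU_i,\qquad \lim_{r\to\infty}r^{\gamma_i}U_i\in(0,\infty).
\end{equation}

\begin{thm}\label{thm:prof}
There is $N_0$ such that, for every $N\ge N_0$, some matrix with all $a_{ij}>0$ admits a profile with $\gamma_1=\dots=\gamma_N=\gamma\in(0,1/8)$.
\end{thm}

\begin{thm}\label{thm:beta}
Let $0<\beta<2$ and $N=N_0+1$. There is a nonnegative matrix, with positive leading $N_0\times N_0$ block, zero last column and nonzero last row, that admits a profile with $\gamma_1=\dots=\gamma_{N_0}=\gamma\in(0,1/8)$ and $\gamma_N=\beta$. No such profile exists if $\beta\ge2$.
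\end{thm}

We solve \eqref{prof} outward on $[0,1]$ and inward on $[1,\infty)$. One parameter per species is used to match the values $z_i(1)$.

\subsection{Networks and the gate}
In this subsection $\gamma=0$ and $r\ge1/2$, except in Lemma \ref{lem:gate}. A {\em network} is a list $\bar U_0=1,\bar U_1,\dots,\bar U_n$ together with inputs $\bar q_i=\sum_{j<i}c_{ij}\bar U_j$, where $c_{ij}\ge0$ and $\inf\bar q_i>0$. Each index $i\ge1$ is of one of two types:
\begin{itemize}
\item {\em slow}: $\bar U_i$ is the response to $\bar q_i$, and the corresponding $\bar z_i$ lies in $(0,2)$ on $[1/2,1]$;
\item {\em fast}: $\bar U_i=\bar q_i(1)/(r\bar q_i)$, and we set $\bar z_i=1$.
\end{itemize}
The index $0$ counts as slow, and we put $\bar v_i=\bar q_i\bar U_i$. By induction, $\bar U_i\in E$ and $\dot{\bar U}_i(\infty)=0$. Fast members tend to zero at infinity, so every $\bar q_i$ contains a slow member. An {\em output} is a nonnegative combination of the $\bar U_j$. Let
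\[
g(r)=\frac{r(r+1)}{(r+1/2)^2}=1-\frac1{(2r+1)^2}.
\]

\begin{lem}\label{lem:net}
The closure $\mathcal O$ in $E$ of the set of all outputs is a convex cone that contains every integer power of $g$.
\end{lem}
\begin{proof}
Two networks can be concatenated, so $\mathcal O$ is a convex cone. Let $q\in\mathcal O$ be rational with $\inf q>0$, and write $q=q_\infty(1+b/r+O(r^{-2}))$. Appending a fast member shows that $1/(rq)\in\mathcal O$.

If $b\ge0$, then also $(1+b/r)/q\in\mathcal O$. For $b>0$, fix a large $D$ by Lemma \ref{lem:large}(a). Then append the response to $Dq'$, where $q'$ is an output close to $q$, and use Lemma \ref{lem:resp}(c). For $b=0$, apply this to $q+\eps/r$ and let $\eps\to0$.

Now let $q=g^j\in\mathcal O$, for which $b=0$. These rules give successively the elements
\[
\frac1q+\frac1{2rq}=\frac{r+1/2}{rq},\qquad \frac q{r+1/2},\qquad q\,\frac{r+1}{r+1/2},\qquad\frac1{gq},\qquad gq
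\]
of $\mathcal O$; the third one has $b=1/2$. Induction from $q=1$ concludes the proof.
\end{proof}

\begin{lem}\label{lem:gate}
There are $0<\theta^-<\theta^+$, $\eps_0>0$ and $L_0$ with the following property on $[1,\infty)$. Let $\gamma$, $\|e\|_E$ and $\|e'\|_E$ be at most $\eps_0$. Let $\theta\in[\theta^-,\theta^+]$ and $\alpha\in[1/5,6/5]$. Then $\theta r^{-\gamma}(g+e)$ has a response $\ph_G$, and $\alpha r^{-\gamma}(\ph_G+e')$ has a response $\ph_K$. Their logarithms have $E$-norm at most $L_0$, and
\[
\pm z_G(1)\le-\eps_0\ \text{ if }\theta=\theta^\pm,\qquad -\tfrac1{10}\le z_K(1)-\alpha^{-1}\le\tfrac{11}{10}.
\]
\end{lem}
\begin{proof}
By Lemma \ref{lem:resp}(c) and compactness, it suffices to prove strict inequalities when $\gamma=0$ and $e=e'=0$. Put $\pi=\dot g/g=1/((r+1)(2r+1))$. Then
\[
\dot\pi+\pi^2+\pi=2(1-r^2)\pi^2\le0 .
\]
So $-\pi$ and $0$ are barriers, and $-\pi\le w_G\le0$ for every $\theta$. It follows that $\dot\ph_G/\ph_G=-(w_G+\pi)\in[-1/6,0]$. Hence $0$ and $1$ are barriers for $w_K$, which gives the bound on $z_K(1)$. For small $\theta$ we have $z_G(1)\ge1/(\theta g(1))-1/6>0$.

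Suppose that $z_G(1)\ge0$. By \eqref{w}, $(rw_G)'\ge y(w_G+\pi)\ge0$, and so $w_G\ge-1/(\theta g(1))$. Integrating and using $w_G\le0$, we find for every $R$
\[
\frac1{g(1)}\ge\int_1^R\frac{r^2}g\Big(\pi-\frac1{\theta g(1)}\Big)\,dr .
\]
Since $r^2\pi\to1/2$, this fails if first $R$ and then $\theta$ are large.
\end{proof}

\subsection{The coefficients}
We choose a small $\delta>0$ and then a large $X$; the requirements appear below. Put $r_j=(1-(7-j)\delta)^{1/2}$ for $1\le j\le6$, and $\xi=r_2/r_4$. The function $g$ is increasing. Fix $\hat r\in(r_6,1)$ and approximate $g+(g(\hat r)/g)^m$, with $m$ large, by Lemma \ref{lem:net}. This gives a network, fixed from now on, and an output $\bar q=\sum c_j\bar U_j$ with
\begin{equation}\label{q}
\|\bar q-g\|_{E[1,\infty)}\le1/X\le\eps_0/4,\qquad \bar q\ge X\text{ on }[r_4,r_6],\qquad\bar q\ge g/2 .
\end{equation}

The species are $0,\dots,n$ and six others: a background $B$, a clock $K$, a shield $S$, two pulses $P_3,P_4$ and a gate $G$. Thus $N_0=n+7$. For small $\eta>0$ let
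\[
\Lambda_j=e^{r_j^2/(2\eta)},\qquad\lambda_i=\eta^{5i}\Lambda_4 ,
\]
and let $D_i=1$ for slow $i$ and $D_i=1/\eta$ for fast $i$. We define a matrix by
\begin{equation}\label{coef}
\begin{aligned}
p_B&=\theta_B^{-1}U_B+\big[\eta^{-1}U_G\big],\\
p_K&=\eta U_B+\big[\theta_K\theta_Gg(1)U_G\big],\\
p_S&=\theta_S^{-1}U_B+\big[\Lambda_1^{-1}U_K\big],\\
p_{P_j}&=\frac{\eta\Lambda_j}{\theta_{P_j}\Lambda_1}U_S+\Big[\frac\eta{\theta_{P_j}\Lambda_j}U_K\Big],&&j=3,4,\\
p_0&=\phi_0+\big[\theta_0^{-1}r_2^2\xi^3U_0\big],&&\phi_0=\frac{\eta^2\Lambda_4}{\Lambda_3}U_{P_3},\\
p_i&=\phi_i+\Big[D_i\sum_{j<i}c_{ij}U_j\Big],&&\phi_i=\frac\eta{\theta_i}\Big(\frac{\lambda_i}{\Lambda_1}U_S+\frac{\eta\Lambda_4}{\lambda_i}U_{P_4}\Big),\\
p_G&=f+\Big[\theta_G\sum_{j\le n}c_jU_j\Big],&&f=\frac{\Lambda_5}{\Lambda_1}U_S,
\end{aligned}
\end{equation}
where $1\le i\le n$. The brackets mark the terms that dominate for $r\ge1$. The vector $\theta$ ranges over a compact box $\Theta$ with
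\[
\theta_B,\theta_S\in[\tfrac12,2],\qquad\theta_K\in[\tfrac14,1],\qquad\theta_0\in[5,7],\qquad\theta_G\in[\theta^-,\theta^+].
\]
The other intervals, all independent of $\gamma$ and $\eta$, are chosen in the next proof.

At the origin we prescribe $U_B=U_K=1$, $U_S=\theta_S$ and $U_0=\xi^{-3}$. Each remaining $U_i(0)$ is fixed by its product with the $U_S$-term of $p_i(0)$. This product is to equal $1$ for $i=P_3,P_4,G$, and
\begin{equation}\label{init}
D_i\,\bar v_i(r_4)\big(1-\bar z_i(r_4)/3\big)\qquad\text{for }1\le i\le n .
\end{equation}
The other terms of $p_i(0)$ are exponentially smaller, so $v_i(0)$ has this value up to a factor $1+o(1)$.

The matrix $F'(U)$ is invertible. Indeed, if $\Pi\zeta=-\zeta$, then starting at an entry of maximal modulus, $\zeta$ changes sign along every edge with $a_{ij}>0$. Every species leads to $B$, and $a_{BB}>0$, so $\zeta=0$. Therefore the integrated form of \eqref{vM} has a unique local regular solution. It depends continuously on the data and is smooth on a ball by elliptic regularity. It continues as long as $U$ stays in a compact subset of $(0,\infty)^{N_0}$.

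\medskip\noindent{\bf Convention.} Limits refer to arbitrary sequences with $\gamma\to0$, $\theta\in\Theta$ and $0<\eta\le\eta_0(\gamma)$. The function $\eta_0(\gamma)\le\gamma^4$ is decreased finitely many times, namely when Lemma \ref{lem:large}(b) or Lemma \ref{lem:small} is used. We pass to subsequences freely. A quantity {\em changes sign in $\theta_i$} if its upper limit is negative when $\theta_i$ is the left endpoint of its interval, and its lower limit is positive when $\theta_i$ is the right endpoint.

\subsection{The interior problem}
Below, $U_j\to\bar U_j$ means locally uniform convergence on $(r_4,1]$.

\begin{prop}\label{prop:in}
For small $\gamma$ and all $\theta\in\Theta$, the regular solution exists on $[0,1]$ and has the following properties.
\begin{itemize}
\item[(a)] For $i=B,S,P_3,P_4$, the quantity $z_i(1)-1$ changes sign in $\theta_i$.
\item[(b)] We have $\phi_0(1)\to0$ and $y_0(1)\in[4.9,7.1]$, and $w_0(1)$ changes sign in $\theta_0$. If $w_0(1)\to0$, then $U_0\to\bar U_0$.
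\item[(c)] Let $1\le i\le n$ and $U_j\to\bar U_j$ for all $j<i$. Then $z_i(1)-\bar z_i(1)$ changes sign in $\theta_i$. If it tends to $0$, then $U_i\to\bar U_i$.
\item[(d)] Let $U_j\to\bar U_j$ for all $j\le n$. Then eventually
\[
z_G(1)+|z_K(1)-3|+|v_G(1)-1|\le C\delta,\qquad f(1)\le Ce^{-c\delta X},
\]
with $c,C$ independent of $\delta$, $X$ and the network. At $r=1$, the bracketed terms of $p_B,p_S,p_{P_j}$ are at least $c/\eta$. In every $p_i(1)$ with $i\ne G$, the other terms are $O(\eta)$ times the bracketed part.
\end{itemize}
\end{prop}
\begin{proof}
We use three consequences of \eqref{vM} and \eqref{z}.
\begin{itemize}
\item If $z(r_1)\le8$ and $\delta$ is small, then $0\le z\le10$ on $[r_1,1]$ whatever $y$ is, because $\dot z\le z(z-1)$ for $z\ge k$. Thus $v\ge cv(r_1)$ there, and $v\asymp v(r_1)$ if $\int y\,d\tau$ is bounded. All species will satisfy $z(r_1)\le8$.
\item If $p\to\infty$ uniformly on $[0,r]$, then $z\to0$ and $v/v(0)\to1$ there.
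\item Across a subinterval of $[r_1,1]$ that shrinks to a point and on which $\int y\,d\tau\to J$, the limiting values jump according to
\begin{equation}\label{jump}
3-z^+=(3-z^-)e^{-J},\qquad v^+=e^Jv^- .
\end{equation}
\end{itemize}

{\em Step 1: the clock.} Put $\lambda=v_K/\eta$, and let $r^\sharp$ be the first radius at which $\lambda=\eta^2\Lambda_5$. Steps 1--3 concern $r\le r^\sharp$. We argue by continuation under the assumption $U_G\le\eta^{3/2}$.

We have $v_B=\theta_B^{-1}U_B^2+O(\eta^{1/2})U_B$. Constants solve \eqref{scalar} when $\gamma=0$ and $p$ is constant. Hence $U_B\to1$ and $z_B=\theta_Br^2+o(1)$. It follows that $p_K=(1+o(1))\eta$ and $U_K=(1+o(1))\lambda$. By Lemma \ref{lem:small},
\begin{equation}\label{clock}
\eta\log\lambda\to r^2/2,\qquad\text{and}\qquad z_K\to3,\quad d\tau\asymp\eta\,d\lambda/\lambda\quad\text{for }r\ge1/2 .
\end{equation}
Next, $p_S\ge U_B/\theta_S$ bounds $y_S$, and $p_S\to1/\theta_S$ locally uniformly on $[0,r_1)$. Thus $z_S(r_1)=\theta_Sr_1^2+o(1)$ and $v_S\asymp1$. Consequently
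\[
U_S\asymp\frac{\Lambda_1}{\Lambda_1+\lambda},\qquad p_G\ge f\ge c\eta^{-2}.
\]
So $z_G\to0$, $v_G\to1$ and $U_G\le C\eta^2$, which improves the assumption. By \eqref{clock}, $r^\sharp\to r_5$.

{\em Step 2: the pulses.} We have
\[
p_{P_j}\asymp\frac\eta{\theta_{P_j}}\Big(\frac{\Lambda_j}{\Lambda_1+\lambda}+\frac\lambda{\Lambda_j}\Big).
\]
By \eqref{clock}, $y_{P_j}d\tau$ concentrates at $r_j$ with mass $J\asymp\theta_{P_j}$. We choose the interval for $\theta_{P_j}$ so that, in \eqref{jump}, $z$ jumps from $0$ to less than $1/2$ at the left endpoint and to more than $3/2$ at the right endpoint. Then $v_{P_j}\asymp1$. As $\Lambda_3^2=\Lambda_2\Lambda_4$, we find that $\phi_0\to0$ locally uniformly off $[r_2,r_4]$, and $\phi_0\to\infty$ locally uniformly on $(r_2,r_4)$. Moreover,
\begin{equation}\label{flood}
\begin{aligned}
\phi_0&\asymp\eta\Lambda_4/\lambda&&\text{if }\lambda\ge\Lambda_3,\\
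\phi_i&\asymp\frac\eta{\theta_i}\Big(\frac{\lambda_i}{\Lambda_1+\lambda}+\frac{\Lambda_1+\lambda}{\lambda_i}\Big)&&\text{if }\lambda\le\Lambda_4,\ i\ge1,\\
\phi_i&\asymp\theta_i^{-1}\eta^{1-5i}\Lambda_4/\lambda&&\text{if }\lambda\ge\Lambda_4,\ i\ge1 .
\end{aligned}
\end{equation}
The constants in Steps 1 and 2 do not depend on $\delta$ or on the network.

{\em Step 3: the network.} Since $p_0^2\ge cv_0$, the function $y_0$ is bounded. In the limit, $U_0=\xi^{-3}$ on $[0,r_2)$, with $z_0(r_2)=\theta_0$ and $M_0(r_2)=r_4^3$. On $(r_2,r_4)$ the limit has $y_0=0$, so $M_0$ is constant and $v_0$ is multiplied by $1-\theta_0(1-\xi)$. Therefore
\[
U_0(r_4+)=\xi^{-3}\big(1-\theta_0(1-\xi)\big)^{1/2}.
\]
The limit $w_0(r_4+)$ has the sign of $1-U_0(r_4+)$, that is, the sign of
\begin{equation}\label{root}
\theta_0-(1+\xi+\dots+\xi^5).
\end{equation}
The sum lies in $(5,6)$ for small $\delta$.

Let $1\le i\le n$. By \eqref{clock} and \eqref{flood}, the measure $y_i\,d\tau$ on $\{\lambda\le\Lambda_4\}$ concentrates at $r_4$, with mass $J_i\le C\theta_i$. Hence $v_i\asymp D_i$ on that set. If $\lambda_i\le\lambda\le2\lambda_i$ and $j<i$, then $\phi_j\ge c\eta^{-4}$ and so $U_j\le C\eta^3$. The bracket in $p_i$ is then $O(\eta^2)$, while $\phi_i\asymp\eta/\theta_i$. It follows that $J_i\ge c'\theta_i$ in the limit, where $c'$ depends only on the constants of Step 2. We choose the interval for $\theta_i$ so that $3(1-e^{-J_i})-\bar z_i(r_4)$ changes sign in $\theta_i$.

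For $\lambda\ge\Lambda_4$ we claim that
\begin{equation}\label{release}
p_i\asymp D_i+\phi_i,\qquad v_i\asymp D_i\qquad(0\le i\le n).
\end{equation}
This is clear for $i=0$. If it holds for all $j<i$, then the bracket in $p_i$ is at most $CD_i$. It is at least $cD_i/(1+\phi_j)$ for some slow $j<i$. If $\phi_j>1$, then \eqref{flood} gives $\phi_i\ge c\eta^{-5}\ge D_i$. So the first estimate holds in every case. It bounds $y_i$, and the second estimate follows.

{\em Step 4: continuation to $r=1$.} For $r\ge r^\sharp$ we assume that $U_K\ge\eta^4\Lambda_5$. Since $p_B^2\ge cv_B$, we have $y_B\le C$, $v_B\asymp1$ and $U_B\le C$. The functions $p_S$ and $p_{P_j}$ are exponentially large. Hence $f\asymp\Lambda_5/U_K$, all the $\phi_i$ are exponentially small, and \eqref{release} persists. This gives in turn $p_G\ge c$, $v_G\asymp1$, $U_G\le C$ and $p_K\le C$. As $v_K\ge cv_K(r^\sharp)=c\eta^3\Lambda_5$, the assumption is improved.

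Also $p_K\ge c\eta$, because $U_G\le\eta$ implies $U_B\ge c$. So for fixed $\eta$ all $v_i$ and $p_i$ are bounded above and away from zero, and the solution reaches $r=1$.

{\em Step 5: proof of (a)--(c).} The functions $y_B$ and $y_S$ are bounded independently of $\delta$, so $z_i(1)=\theta_i+O(\delta)+o(1)$ for $i=B,S$. After their jumps the pulses obey $\dot z=z(z-1)$ in the limit, which preserves the sign of $z-1$. This proves (a).

On $(r_4,1]$ the limit of $w_0$ solves $\dot w=w(w-1+y/2)$, so it keeps the sign of \eqref{root}. If it vanishes, then $U_0\equiv1$ there. Finally $y_0(1)=\theta_0+O(\delta)+o(1)$. This proves (b).

Under the hypothesis of (c), the limit of $z_i$ solves the same equation \eqref{z} as $\bar z_i$ on $(r_4,1]$, with $y=0$ if $i$ is fast. It starts from $3(1-e^{-J_i})$. The change of sign follows, since solutions cannot cross. If the limit agrees with $\bar z_i$ at $r=1$, it agrees with it throughout. Then \eqref{init} and \eqref{jump} give $v_i/D_i\to\bar v_i$, and so $U_i\to\bar U_i$.

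{\em Step 6: proof of (d).} Now $\sum c_jU_j\to\bar q\ge g/2$ on $[r^\sharp,1]$. So $y_G$ and $p_K$ are bounded there, independently of $\delta$ and the network. This gives the bounds on $z_G$ and $v_G$. The bound on $z_K$ follows from $|z_K-k|^{\displaystyle\cdot}\le90$.

Put $\nu=v_K/\Lambda_5$, so that $\nu(r^\sharp)=\eta^3$ and $f\asymp p_K/\nu$. On $[r^\sharp,r_6]$, \eqref{q} gives $p_K\le C\eta+C/(X+f)$. Hence
\[
p_K\le C\big(\eta+\min\{\nu^{1/2},1/X\}\big).
\]
For large $X$ it follows that $\dot\nu/\nu\ge c/p_K$, and therefore
\[
c\delta\le C\int_{\eta^3}^{\nu(r_6)}\big(\eta+\min\{\nu^{1/2},1/X\}\big)\frac{d\nu}\nu\le o(1)+\frac CX\big(1+\log X+\log^+\nu(r_6)\big).
\]
If $X$ is large in terms of $\delta$, we obtain $\nu(1)\ge c\nu(r_6)\ge ce^{c\delta X}$. This bounds $f(1)$. Then $U_G(1)\asymp1$, and the last assertions follow from \eqref{coef} and Step 4.
\end{proof}

We now add a number $\eps=\eps(\gamma,\eta)>0$ to every entry of the matrix \eqref{coef}. By continuous dependence and the compactness of $\Theta$, we can take $\eps$ so small that the solution still exists on $[0,1]$, and that the following quantities change by $o(1)$ uniformly in $\theta$: the functions $\log U_i$ and $z_i$, and the numbers
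\begin{equation}\label{alpha}
\alpha_{ij}:=a_{ij}U_j(1).
\end{equation}
We require the change in \eqref{alpha} to be at most $\eta$. From now on $(a_{ij})$ denotes this positive matrix.

\subsection{The exterior problem}
We work on $[1,\infty)$. Let $\mathcal J_i$ be the set of indices in the bracket of $p_i$. Put $A_i=D_i$ for $1\le i\le n$ and $A_G=\theta_G$. For the other species, $\mathcal J_i$ has one element $j$ and we put $A_i=\alpha_{ij}$. A nonnegative matrix $\alpha$ is {\em admissible} if
\begin{gather*}
\alpha_{00}\in[\tfrac1{10},\tfrac29],\qquad\alpha_{KG}\in[\tfrac9{10}\theta_K,\tfrac{10}9\theta_K],\qquad\alpha_{BG},\alpha_{SK},\alpha_{P_jK}\ge\eta^{-1/2},\\
|\alpha_{ij}/D_i-c_{ij}|\le\eps_1\ \ (j<i\le n),\qquad|\alpha_{Gj}/\theta_G-c_j|\le\eps_1\ \ (j\le n),\qquad\alpha_{GS}\le\eps_2\theta_G,
\end{gather*}
and all its other entries satisfy $\alpha_{ij}\le\eta^{1/2}A_i$.

Let $\mathcal C$ be the set of all $(h,(e_i))$ with
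\[
|h|\le\gamma^{1/4},\quad|\dot h|\le\gamma^{1/2},\quad\|e_G\|_E\le\eps_0/2,\quad\|e_i\|_E\le\eta^{1/4}\ \ (i\ne G).
\]
It is convex, and compact for locally uniform convergence. In the order $0,\dots,n,G,K,B,S,P_3,P_4$ we define $\ph_i$ as the response to $p_i$, where
\begin{equation}\label{ext}
r^\gamma p_0=\alpha_{00}(e^h+e_0),\qquad r^\gamma p_i=\sum_{j\in\mathcal J_i}\alpha_{ij}\ph_j+A_ie_i\quad(i\ne0).
\end{equation}
We write $w_i^{\rm ex},z_i^{\rm ex}$ for the corresponding values at $r=1$, and we set
\[
\tilde h=\tfrac12(h+\log\ph_0),\qquad\tilde e_i=A_i^{-1}\sum_{j\notin\mathcal J_i}\alpha_{ij}\ph_j .
\]

\begin{prop}\label{prop:ex}
There are $\eps_1,\eps_2>0$, with $\eps_2$ independent of $\delta$ and the network, such that the following holds for small $\gamma$ and admissible $\alpha$. The responses exist and depend continuously on the data, and $(\tilde h,\tilde e)\in\mathcal C$. Lemma \ref{lem:gate} applies to $G$ and $K$. Moreover, $w_0^{\rm ex}\to0$, and $z_i^{\rm ex}\to1$ for $i=B,S,P_3,P_4$. If $\alpha_{jl}/D_j\to c_{jl}$ for all $l<j\le i$, where $1\le i\le n$, then $z_i^{\rm ex}\to\bar z_i(1)$.
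\end{prop}
\begin{proof}
For species $0$ we have $y\ge4$ and $|\dot p_0/p_0-\gamma|\le\sigma:=\gamma^{1/2}+C\gamma$. So $\pm3\sigma/2$ are barriers for $w_0$. Consequently
\[
|\dot{\tilde h}|=|\gamma-w_0/2|+O(\eta^{1/4})\le\tfrac34\gamma^{1/2}+C\gamma\le\gamma^{1/2}.
\]
By \eqref{amp}, $|\log\ph_0|\le C\gamma^{1/2}$, and thus $|\tilde h|\le\gamma^{1/4}$. Also $\ph_0\to1$ in $E$.

Next we show by induction on $i\le n$ that $\ph_i$ exists and is as close to $\bar U_i$ in $E$ as we wish, and that $z_i^{\rm ex}$ is as close to $\bar z_i(1)$ as we wish. This requires only that $\gamma$ and the differences $\alpha_{jl}/D_j-c_{jl}$, $j\le i$, be small. We show at the same time that $\ph_i$ is flat as $\eta\to0$ with $\gamma$ fixed.

For slow $i$ these claims follow from Lemma \ref{lem:resp}(a),(c). For fast $i$, the input $r^\gamma p_i/D_i$ is flat and close to $\bar q_i$ in $E$, so Lemma \ref{lem:large}(b) applies. It shows that $w_i$ is close to $1$ on any given compact set. It also shows that $\ph_i$ and $\dot\ph_i$ are small for large $r$, and that $\ph_i$ is flat. This completes the induction.

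We fix $\eps_1$ so that $\theta_G^{-1}\sum_{j\le n}\alpha_{Gj}\ph_j$ is within $\eps_0/4$ of $\bar q$ in $E$. By \eqref{q}, Lemma \ref{lem:gate} applies. The responses $\ph_G,\ph_K$ are flat by Lemma \ref{lem:resp}(a), so Lemma \ref{lem:large}(b) applies to $B,S,P_3,P_4$. In particular $\|\ph_S\|_E\le C(L_0)$, and all the $\ph_j$ are bounded in $E$.

Hence $\|\tilde e_i\|_E\le C\eta^{1/2}$ for $i\ne G$, and $\|\tilde e_G\|_E\le\eps_2C(L_0)+C\eta^{1/2}$. We take $\eps_2=\eps_0/(4C(L_0))$. Continuity follows from Lemma \ref{lem:resp}(c).
\end{proof}

\subsection{Proof of Theorem \ref{thm:prof}}
Given $(\theta,h,e)\in\Theta\times\mathcal C$, solve the interior problem and form the matrix \eqref{alpha}. Make it admissible by truncating each entry to its allowed interval, the bracketed entries first. Solve \eqref{ext} with this matrix, and put $\mu_i=z_i(1)-z_i^{\rm ex}$. With ${\rm proj}$ the nearest-point projection onto $\Theta$, the map
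\[
(\theta,h,e)\mapsto\big({\rm proj}(\theta-\mu),\tilde h,\tilde e\big)
\]
is continuous from $\Theta\times\mathcal C$ to itself. By the Schauder--Tychonoff theorem it has a fixed point. There, $\mu_i\ge0$ if $\theta_i$ is a left endpoint, $\mu_i\le0$ if it is a right endpoint, and $\mu_i=0$ otherwise. Thus, along a sequence of fixed points, any $\mu_i$ that changes sign in $\theta_i$ is eventually zero.

By Propositions \ref{prop:in}(a) and \ref{prop:ex}, this applies to $B,S,P_3,P_4$. By Proposition \ref{prop:in}(b), the entry $\alpha_{00}$ is not truncated and $\mu_0=w_0(1)+o(1)$. Hence $\mu_0=0$ and $U_0\to\bar U_0$.

Let $1\le i\le n$, and suppose that $U_j\to\bar U_j$ for $j<i$. Since $\bar U_j(1)=1$, we have $\alpha_{jl}/D_j\to c_{jl}$ for $l<j\le i$. So $\mu_i=z_i(1)-\bar z_i(1)+o(1)$. Proposition \ref{prop:in}(c) gives $\mu_i=0$ and $U_i\to\bar U_i$. By induction this holds for all $i\le n$, and Proposition \ref{prop:in}(d) applies. In particular
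\[
\alpha_{GS}\le Ce^{-c\delta X}+o(1),\qquad\alpha_{KG}=\theta_K\big(1+O(\delta+X^{-1}+e^{-c\delta X})\big).
\]
We choose $\delta$ small and then $X$ large, in terms of the constants in (d), $\theta^\pm$, $\eps_0$ and $\eps_2$. Then eventually no entry is truncated, $0\le z_G(1)<\eps_0/2$ and $|z_K(1)-3|<1/4$.

By Lemma \ref{lem:gate}, $\mu_G$ changes sign in $\theta_G$. The same lemma gives $z_K^{\rm ex}\ge3.5$ if $\theta_K=1/4$, and $z_K^{\rm ex}\le2.3$ if $\theta_K=1$. So $\mu_K$ changes sign in $\theta_K$. We conclude that $\mu=0$ for small $\gamma$.

Define $U_i=U_i(1)r^{-\gamma}\ph_i$ for $r\ge1$. At the fixed point $e^h=\ph_0$ and $e=\tilde e$, so \eqref{ext} becomes $p_i=\sum_ja_{ij}U_j$. The functions $v_i$ and $z_i$, and hence $M_i$, are continuous at $r=1$. Thus $U$ solves \eqref{vM} for all $r$. Lemma \ref{lem:resp}(a) gives the limits in \eqref{prof}.

This proves the theorem for $N=N_0$. To add a species, split one $U_i$ into two equal halves and duplicate the $i$th row and column. \qed

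\subsection{Proof of Theorem \ref{thm:beta}}
Take a profile from the sequence above. Let the new species have $p=d\,U_G$ with $d>0$, and consider the regular solution of \eqref{scalar} with exponent $\beta$. Now $k=3-\beta>1$. We put $z_*=(1+k)/2$.

By Step 1 above, $U_G(0)\to0$ and $U_G/U_G(0)\to1$ uniformly on $[0,1/2]$. For fixed $d$, Lemma \ref{lem:small} therefore gives $z(1/2)>z_*$ far enough along the sequence. The inequality $z\ge z_*$ persists by \eqref{z}. Where $y\le(z_*-1)/2$ we then have $\dot z\ge z(z-1)/2$. If this holds on $[1,R_\beta]$, with $R_\beta$ depending only on $\beta$, then $z$ blows up.

By Lemma \ref{lem:gate} and Proposition \ref{prop:in}(d), $U_G\asymp r^{-\gamma}$ on $[1,\infty)$ uniformly along the sequence. So we can fix first a large $d=d_+$, and then a member of the sequence, for which $v$ vanishes at a finite radius.

Let $L$ bound $|\dot U_G/U_G-\beta|$ on $[1,\infty)$. Choose $R\ge1$ so that $y\ge(L+3)^2$ for $r\ge R$ and all $d\le d_+$. By \eqref{w}, for $r\ge R$ the inequality $w>L+2$ forces $v$ to vanish later, whereas $w<-L-2$ persists and keeps $v$ positive.

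Consider two subsets of $(0,d_+]$. In the first, $v$ has a zero. In the second, $v$ is positive up to some $r\ge R$ at which $w<-L-2$. They are disjoint. Both are open, since $v'=-M/r^2<0$ at a first zero. The first contains $d_+$. The second contains all small $d$, by Lemma \ref{lem:small} on $[0,R]$. Hence some $d$ lies in neither. For this $d$, $v$ is positive and $w$ is bounded, and \eqref{amp} shows that $r^\beta U$ has a positive limit.

If $\beta\ge2$, then $k\le1$, and \eqref{z} gives $z\le1$ for every positive regular solution. Since $p\asymp r^{-\gamma}$ at infinity, $\dot v/v\ge y-1$ makes $v$ grow faster than any power. So there is no profile. \qed

\section{Application to the no-flux problem}\label{sec:app}
\begin{thm}\label{thm:main}
Let $(a_{ij})$, $\gamma$ and $\gamma_i$ be given by Theorem \ref{thm:prof} or Theorem \ref{thm:beta}. Let $\Omega\subset\R^3$ be a smooth bounded domain, and let $x_0\in\Omega$, $a_{i0}\ge0$ and $b_{i0},b_{ij}\in\R$ be arbitrary. Then there are $T_*>0$ and a smooth positive solution of \eqref{P} on $\overline\Omega\times[0,T_*)$ such that, for every $i$,
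\[
u_i(x,t)\asymp\big(|x-x_0|+(T_*-t)^{1/(2+\gamma)}\big)^{-\gamma_i}.
\]
In particular, $u_i(x_0,t)\to\infty$ as $t\uparrow T_*$, and $\|u_i(t)\|_{L^p(\Omega)}\to\infty$ for every $p\ge3/\gamma_i$.
\end{thm}
Theorem \ref{thm:prof} thus yields assertion (i) of the Introduction. Theorem \ref{thm:beta} with $\beta\ge3/p$ yields (ii).

We place the singularity at $(x,t)=(0,0)$. With $\kappa=2+\gamma$ and $R(t)=(\kappa|t|)^{1/\kappa}$, the function
\[
u_i^*(x,t)=R^{-\gamma_i}U_i(|x|/R),\qquad t<0,
\]
solves $\dt u=\Delta F(u)$. It is invariant under the dilations
\[
(T_sh)_i(x,t)=s^{\gamma_i}h_i(sx,s^\kappa t).
\]
Fix a function $\rho\asymp|x|+|t|^{1/\kappa}$, smooth away from the origin, with $\rho(sx,s^\kappa t)=s\rho(x,t)$. By \eqref{prof}, $u^*$ extends continuously to $t=0$, $x\ne0$, and $u_i^*\asymp\rho^{-\gamma_i}$. The local $L^q$ and Schauder estimates for $\dt v=F'(u^*)\Delta v$, $v=F(u^*)$, show that this extension is smooth.

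\subsection{Analysis of the linearised system}
Let $Lh=\dt h-\Delta(F'(u^*)h)$, so that $LT_s=s^\kappa T_sL$. Fix $q>5$ and put $\Sigma=\{1/2<\rho<2,\ t<0\}$. For $\nu\in(0,\gamma)$ define
\begin{align*}
\|h\|_{\mathcal X}&=\sup_{j\in\mathbb Z}2^{-j\nu}\Big(\|(h^j,\nabla h^j)\|_{L^\infty(\Sigma)}+\|(\dt h^j,D^2h^j)\|_{L^q(\Sigma)}\Big),\qquad h^j=T_{2^j}h,\\
\|f\|_{\mathcal Y}&=\sup_{j\in\mathbb Z}2^{j(\kappa-\nu)}\|T_{2^j}f\|_{L^q(\Sigma)} .
\end{align*}
For functions on a subdomain we restrict the norms accordingly.

\begin{lem}\label{lem:inv}
For some $\nu\in(0,\gamma)$, the operator $L$ has a bounded right inverse $\mathcal G_0:\mathcal Y\to\mathcal X$ on $\R^3\times(-\infty,0)$.
\end{lem}
\begin{proof}
Choose a smooth $\psi(\rho)$ supported in $1/2<\rho<2$ with $\sum_j\psi(2^{-j}\rho)=1$. Choose a smooth $\chi(\rho)$ equal to $1$ on $\Sigma$ and supported in $1/4<\rho<4$. Modify $u^*$ in $\{\rho<1/4\}$ so that it becomes smooth and positive. Let $\mathcal S$ be the solution operator for the modified $L$, with zero initial and Neumann data, on a cylinder containing $\{\rho\le4,\ t<0\}$.

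For $g_j\in L^q(\Sigma)$, put $h=\sum_j2^{j\kappa}T_{2^{-j}}(\chi\mathcal Sg_j)$. The sum is locally finite, and $Lh=f$ holds if
\begin{equation}\label{toep}
g_j+\sum_{|l|\le2}K_lg_{j-l}=\psi\,T_{2^j}f,\qquad K_lg:=\psi\,T_{2^l}[L,\chi]\mathcal Sg .
\end{equation}
The commutator has first order, so each $K_l$ is compact on $L^q(\Sigma)$. By causality,
\[
\|K_lg(\cdot,t)\|_\infty\le C\|g\|_{L^q(\Sigma\cap\{t'<2^{l\kappa}t\})} .
\]
For $m\ge1$ let $|g|_m=\sup_{t<0}|t|^m\|g\|_{L^q(\Sigma\cap\{t'<t\})}$, which is a finite norm. Integrating the last bound gives
\[
|K_lg|_m\le C\,2^{-l\kappa m}\,m^{-1/q}\,|g|_m ,
\]
with $C$ independent of $m$. Hence $Z(\zeta)=I+\sum_l\zeta^{-l}K_l$ is injective at $\zeta=2^{-\kappa m}$ for large $m$, and therefore invertible there. By the analytic Fredholm theorem, $Z$ is invertible outside a discrete subset of $\mathbb C\setminus\{0\}$.

Choose $\nu\in(0,\gamma)$ so that the circle $|\zeta|=2^{\nu-\kappa}$ avoids this set. Near the circle we have $Z^{-1}=\sum_lB_l\zeta^{-l}$, with $\sum_l\|B_l\|2^{-l(\nu-\kappa)}<\infty$. Then $g_j={\rm Re}\sum_lB_l(\psi T_{2^{j-l}}f)$ solves \eqref{toep}, and $\|g_j\|_{L^q}\le C2^{j(\nu-\kappa)}\|f\|_{\mathcal Y}$. This gives $\|h\|_{\mathcal X}\le C\|f\|_{\mathcal Y}$.
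\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}
Replacing $u$ by $\mu^{-1}u(x,t/\mu)$ shows that it suffices to treat the coefficients $\mu a_{i0}$, $\mu b_{i0}$, $b_{ij}$ for one $\mu\in(0,1]$. We denote the corresponding reaction term by $b_\mu(u)$.

Let $\overline{B_{5\varrho}}\subset\Omega$. For $j=1,2,3$, let $\zeta_j(x)\in[0,1]$ be smooth, equal to $1$ on $B_{j\varrho}$ and supported in $B_{(j+1)\varrho}$. Let $\zeta_0$ vanish on $B_{\varrho/2}$ and equal $1$ outside $B_\varrho$. On $\Omega\times(-1,0)$ put
\[
\bar u=\zeta_3u^*+(1-\zeta_3)(1,\dots,1),\qquad\bar Lh=\dt h-\Delta(F'(\bar u)h).
\]
Let $\mathcal S'$ be the solution operator for $\bar L$ on this cylinder, with zero initial and Neumann data, after $\bar u$ has been made smooth and positive in $B_{\varrho/2}$. Define
\[
\mathcal Gg=\zeta_2\,\mathcal G_0(\zeta_1g)+\zeta_0\,\mathcal S'\big((1-\zeta_1)g\big),
\]
where $\zeta_1g$ is extended by zero. Then $\mathcal G:\mathcal Y\to\mathcal X$ is bounded, $\partial_{\bf n}\mathcal Gg=0$, and $\bar L\mathcal G=I+\mathcal K$. The error $\mathcal Kg$ consists of first-order commutators. It vanishes for $|x|<\varrho/2$ and satisfies $\|\mathcal Kg\|_\infty\le C\|g\|_{\mathcal Y}$.

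Since $F$ is quadratic, $u=\bar u+h$ with $h=\mathcal Gg$ solves the problem on $(-T,0)$ if
\begin{equation}\label{fix}
g=1_{(-T,0)}\Big(\Delta F(\bar u)-\dt\bar u-\mathcal Kg+\mu\,{\rm diag}(a_{i0})\Delta(\bar u+h)+\Delta F(h)+b_\mu(\bar u+h)\Big).
\end{equation}
We estimate the right-hand side on the ball $\|g\|_{\mathcal Y}\le\epsilon\le1$.
\begin{itemize}
\item The term $\Delta F(\bar u)-\dt\bar u-\mathcal Kg$ is bounded and vanishes near $x=0$. Its norm and Lipschitz constant are $O(T^{1/q})$.
\item Since $\nu<\gamma$, the linear diffusion term has norm and Lipschitz constant $O(\mu)$.
\item The product rule gives $\|\Delta F(h)-\Delta F(h')\|_{\mathcal Y}\le C(\|h\|_{\mathcal X}+\|h'\|_{\mathcal X})\|h-h'\|_{\mathcal X}$.
\item The $i$th reaction term is $O(\rho^{-\gamma_i-2})$, while the weight of $\mathcal Y$ allows $\rho^{-\gamma_i-2-(\gamma-\nu)}$. This gain handles small $\rho$, and the shortness of $(-T,0)$ handles the rest. So its norm and Lipschitz constant tend to zero with $T$.
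\end{itemize}
Choosing first $\epsilon$ and then $\mu$ and $T$ small, we find that \eqref{fix} is a contraction of the ball. Its fixed point satisfies
\[
|h_i|\le C\epsilon\rho^{\nu-\gamma_i}\le\bar u_i/2 .
\]
Hence $u_i\asymp\rho^{-\gamma_i}$. The solution belongs to $W^{2,1}_q$ away from $t=0$, so the Schauder estimates make it smooth on $\overline\Omega\times(-T,0)$. We take $u(\cdot,-T/2)$ as initial datum, shift the time and undo the scaling. \qed

\end{document}
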